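\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}

\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\tower}{\operatorname{tower}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Threshold of Additive Approximation\\ for Edge-Deletion Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a family of graphs $\F$, let $E'_\F(G)$ be the least number of edges whose deletion leaves the $n$-vertex graph $G$ with no copy of a member of $\F$. Alon, Shapira and Sudakov proved that $E'_\F(G)$ can be approximated efficiently within $\epsilon n^2$ for every fixed $\epsilon>0$, and that an error of $n^{2-\delta}$ is $NP$-hard to achieve when $\F$ has no bipartite member. We locate the transition between these two regimes for every finite family of graphs of large chromatic number, and in particular for every large clique.
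\begin{enumerate}
\item[(1)] For some constant $C$, it is $NP$-hard to approximate $E'_\F(G)$ within $n^2/2^{C\log^* n}$.
\item[(2)] For some constant $c>0$, an error of $n^2/2^{c\log^* n}$ is achievable in polynomial time.
\end{enumerate}
Item (2) follows from known results, and item (1) is our main theorem. It implies that, unless $P=NP$, the optimal dependence on $\epsilon$ of an approximation scheme for these problems is a tower of height $\Theta(\log(1/\epsilon))$. Thus the tower-type running time that comes with the regularity method cannot be avoided by any algorithm. The proof combines secret sharing, a sum-of-squares identity and a multiscale way of hiding inner products.
\end{abstract}

\section{Introduction}\label{intro}

\subsection{Definitions, background and motivation}

This paper asks how accurately one can compute, in polynomial time, the distance of a graph from avoiding a given list of subgraphs. A graph is \emph{$\F$-free} if it contains no member of the family $\F$ as a subgraph, induced or not.

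\begin{definition}[$E_\F(G)$]
For a graph $G$ on $n$ vertices, $E'_\F(G)$ is the minimum number of edges whose deletion makes $G$ $\F$-free, and $E_\F(G)=E'_\F(G)/n^2$.
\end{definition}

Alon, Shapira and Sudakov \cite{ASS} proved two general theorems about this parameter. First, for every $\F$ and every fixed $\epsilon>0$, one can approximate $E_\F$ within $\epsilon$ in time $f(\epsilon)n^2$. Second, if no member of $\F$ is bipartite, then for every fixed $\delta>0$ it is $NP$-hard to approximate $E_\F$ within $n^{-\delta}$.

The algorithm uses a strong form of Szemer\'edi's regularity lemma, so $f$ grows enormously fast. Tower-type bounds are necessary in the regularity lemma itself \cite{Gowers}, but in algorithmic applications they have often proved to be an artifact of the method. For example, the distance from $k$-colorability can be approximated in time $2^{\mathrm{poly}(1/\epsilon)}n^{O(1)}$ \cite{GGR,FK}. The hardness theorem of \cite{ASS} is consistent with such an algorithm for every finite $\F$. Which of the errors between a constant and $n^{-\delta}$ can really be achieved, and how fast must $f$ grow?

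\subsection{Hardness just below constant error}

Put $\tower(0)=1$, $\tower(k+1)=2^{\tower(k)}$, and $\tower(x)=\tower(\lceil x\rceil)$ for real $x\ge0$. Let $\log^* n$ be the least $k$ with $\tower(k)\ge n$. Our main result is that hardness sets in almost as soon as the error tends to zero.

\begin{theo}\label{main}
Let $\F$ be a finite nonempty family of graphs, each of chromatic number at least $2000$. There is a constant $C=C(\F)$ such that it is $NP$-hard to approximate $E_\F$ within an additive error of $2^{-C\log^* n}$.
\end{theo}

We have not tried to optimize the number $2000$. The example of $k$-colorability shows why $\F$ is assumed to be finite.

\subsection{A matching algorithm}

Theorem \ref{main} is best possible up to the value of $C$. This follows by combining results of \cite{Fox,GKS,FLZ}.

\begin{prop}\label{alg}
For every finite $\F$ there is a deterministic algorithm which, given $G$ and $0<\epsilon<1/2$, approximates $E_\F(G)$ within $\epsilon$ in time $\tower(O(\log(1/\epsilon)))\cdot n^2$. In particular, for some $c=c(\F)>0$, an error of $2^{-c\log^* n}$ is achievable in polynomial time.
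\end{prop}

Thus, for the families in Theorem \ref{main}, the threshold of approximability is $2^{-\Theta(\log^* n)}$. The height of the tower in Proposition \ref{alg} is also of the right order.

\begin{coro}\label{time}
Let $\F$ be as in Theorem \ref{main}. There is $c>0$ for which the following holds. Unless $P=NP$, no algorithm, given $G$ and $\epsilon$, approximates $E_\F(G)$ within $\epsilon$ in time $\tower(c\log(1/\epsilon))\cdot n^{O(1)}$. Unless $NP$ has quasi-polynomial time algorithms, none does so in time $n^{\tower(c\log(1/\epsilon))}$.
\end{coro}

\subsection{Related work}

\subsubsection{Hardness of edge-modification problems}

The systematic study of these problems was begun by Yannakakis \cite{Y}. The hardness theorem of \cite{ASS} has been extended to many hereditary properties \cite{AS} and to generalized Tur\'an problems \cite{CHLMX,GLS}. Gishboliner and Honest \cite{GH} recently completed the classification of the graphs $H$ for which computing $E'_H$ exactly is $NP$-hard. All these results concern exact computation or polynomially small normalized errors. We know of no earlier hardness result for $E_\F$ with an error of $n^{-o(1)}$. Non-elementary lower bounds on running times under the assumption $P\neq NP$ are known in a different setting, that of model checking \cite{FG}.

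\subsubsection{Distance estimation and the removal lemma}

The number of vertices one must sample in order to estimate $E_\F$ is governed by the graph removal lemma \cite{HKLLS,GKS,CS}, for which Fox \cite{Fox} proved a bound of $\tower(O(\log(1/\epsilon)))$. Hard instances must therefore be graphs that are far from $\F$-free and yet contain very few forbidden subgraphs. The classical graphs of this kind \cite{Behrend,RS,Alon} are only at distance $e^{-O(\sqrt{\log n})}$ from being $\F$-free, which is far too little for Theorem \ref{main}. Most of our work goes into constructing denser ones that can also carry an arbitrary instance of vertex cover.

\subsubsection{Sources of the techniques}

The sum-of-squares argument of Section \ref{squares} descends from Behrend's construction \cite{Behrend}, and concentration of distances was used in a related way by Alon, Moitra and Sudakov \cite{AMS}. Section \ref{linear} uses Shamir's secret sharing \cite{Shamir} and the multiplication of shares from \cite{BGW}. Proving a statement through the pairwise consistency of simulated parties goes back to \cite{IKOS}, and our recursion is in the spirit of proof composition \cite{AroraSafra}. Section \ref{hidden} was suggested by the fact that the expectation of a sum of three non-integrable random variables is not determined by their marginals \cite{Simons,PRWW}, and its telescoping sum is that of multilevel Monte Carlo \cite{Giles}. The inner product test of Section \ref{recursion} is similar to one in \cite{FLNRRS}. Encoding vertex cover by edges that meet at one vertex of the forbidden graph appears in \cite{AS,GH}.

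\subsection{Organization}

Section \ref{prelim} introduces certificates, the main object of the paper. Section \ref{overview} outlines the proof and states the main technical result, Theorem \ref{cert}, with the two lemmas behind it. These are proved in Sections \ref{halving} and \ref{recursion}. Theorem \ref{main} is deduced in Section \ref{hardness}, and Proposition \ref{alg} and Corollary \ref{time} in Section \ref{algorithms}. Section \ref{open} lists some open problems. All logarithms are to base $2$.

\section{Reductions and Certificates}\label{prelim}

The assumption on the chromatic number is used only through the following lemma.

\begin{lemma}\label{network}
Every graph of chromatic number at least $2000$ has a subgraph $\Gamma$, with disjoint vertex sets $T=\{t_0,t_1,t_2,t_3\}$ and $B=\{b_1,\dots,b_5\}$, such that:
\begin{enumerate}
\item The vertex $t_0$ is adjacent to $t_1,t_2,t_3$, the graph $\Gamma-T$ is connected, and every vertex has at least ten neighbors outside $T$.
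\item For every $v\notin B$, each two vertices of $P_v=B\cup\{v\}$ can be joined by three paths so that the interiors of these $45$ paths are nonempty, pairwise disjoint, and disjoint from $P_v\cup T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph has a subgraph of minimum degree at least $1999$. By Mader's theorem \cite{Mader}, average degree at least $4k$ forces a $k$-connected subgraph, so there is a $499$-connected subgraph $\Gamma$. Choose $t_0$, three of its neighbors, and any five further vertices as $B$. Item 1 is immediate.

For item 2, choose $15$ neighbors of each vertex of $P_v$, all distinct and outside $P_v\cup T$, and pair them up according to the required paths. Thomas and Wollan \cite{TW} proved that in a $10k$-connected graph any $k$ disjoint pairs of vertices can be joined by disjoint paths. Apply this to $\Gamma-(P_v\cup T)$ with $k=45$.
\end{proof}

Until the end of Section \ref{recursion} we fix such a $\Gamma$, put $U=V(\Gamma)$ and $h=|U|$, and allow implicit constants to depend on $\Gamma$. For each $v\in U$ we fix ten distinct edges $e_1(v),\dots,e_{10}(v)$ from $v$ to vertices outside $T$.

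A \emph{state} is an element $x$ of a product $X=\prod_{v\in U}X_v$ of finite sets, and $x_v$ is the \emph{data} of $v$. A \emph{relation} is a subset of $X$. A \emph{check} is a condition on $(x_v,x_w)$, where $vw$ is an edge of $\Gamma$ that is not contained in $T$.

\begin{definition}[Size of a relation]
A relation $R\subseteq X$ has \emph{size at most $S$} if there is a Boolean circuit of fan-in two, with at most $S$ inputs and gates in total, as follows. Each input is either \emph{free} or is an arbitrary Boolean function of the data of one vertex, and $x\in R$ if and only if the circuit accepts for some setting of the free inputs.
\end{definition}

\begin{definition}[Reductions and certificates]\label{reduction}
Let $A=\prod_{v\in U}A_v$, and view $X\times A$ as a set of states in which $v$ holds $(x_v,a_v)$. A \emph{$(\Delta,\delta)$-reduction} from $R\subseteq X$ to $R'\subseteq X\times A$ consists of a set of checks on $X\times A$ and, for each $x\in R$, a distribution $\mu_x$ on $A$, such that:
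\begin{enumerate}
\item[(R1)] If $(x,a)\in R'$ passes all the checks, then $x\in R$.
\item[(R2)] If $x\in R$ and $a\sim\mu_x$, then with probability at least $1-\delta$ the state $(x,a)$ passes all the checks and lies in $R'$.
\item[(R3)] If $x\in R$ and $a\sim\mu_x$, then $(a_v)_{v\in T}$ is uniformly distributed on $\prod_{v\in T}A_v$. Moreover, for any two vertices $v,w$, each value of $(a_v,a_w)$ has probability at most $\Delta/(|A_v||A_w|)$.
\end{enumerate}
The \emph{length} of the reduction is $\max_v\log|A_v|$. A \emph{$(\Delta,\delta)$-certificate} for $R$ is a reduction with $R'=X\times A$.
\end{definition}

Reductions can be composed: draw the data of the second one given the state produced by the first, and draw it uniformly if that state is outside $R'$. The lengths add, the errors $\delta$ add, and the parameters $\Delta$ multiply. Also, for any $Q\subseteq X$, a reduction from $R$ to $R'$ is a reduction from $R\cap Q$ to $R'\cap(Q\times A)$.

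All our reductions are \emph{explicit}. By this we mean that, given a circuit of size $S$ and the tables of its input functions, the checks, the new circuit and its input functions can be written down in time polynomial in $|X|$ and $2^S$. The distributions $\mu_x$ are used only in the analysis.

We use two ways of storing information so that (R3) holds.

\paragraph{Edge values.} To give an edge $vw\not\subseteq T$ a value $s$ in a finite abelian group, draw a fresh uniform element $\rho$, give $\rho$ to $v$, and give $s-\rho$ to $w$. Bit strings are added modulo $2$. In an arbitrary state, the \emph{value} of the edge is the sum of the two stored elements, so a check on $vw$ may use it.

Suppose that we give values to several edges, and that the list of values of each single edge has density at most $\Delta$ with respect to the uniform distribution. Then the new data satisfy (R3), \emph{however the values of different edges depend on each other}. Indeed, two vertices hold both summands only for the edge joining them, and $T$ holds both summands for no edge.

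\paragraph{Shared strings.} To \emph{share} a bit string, give $b_1,b_2,b_3$ three random strings whose sum modulo $2$ is the given one. Any two of them are independent and uniform, so (R3) holds with $\Delta=1$.

\begin{definition}[Queries]
A \emph{query at $v$} consists of bit strings $\pi',\pi''$ stored as values of the edges $e_9(v),e_{10}(v)$, a shared string $\gamma$, and a function $f$. The query is \emph{correct} in a state if $\pi'=\pi''$ and $f(x_v,\pi')=\gamma$. Its \emph{length} is $|\pi'|+|\gamma|$.
\end{definition}

In our application $\pi'$ names a few positions in a long vector held by $v$, and $f$ returns the entries in these positions.

\section{Overview of the Proof of Theorem \ref{main}}\label{overview}

A certificate defines a graph with one class for each vertex of $\Gamma$. The class of $v$ consists of the possible data of $v$, and two vertices are adjacent if they pass the relevant checks. By (R1), every copy of $\Gamma$ with one vertex in each class encodes a solution of $R$. By (R2) and (R3), these copies are spread so evenly that deleting much less than a $1/\Delta$ fraction of the pairs destroys few of them. We will take for $R$ the statement that three labels form an edge of a given hypergraph on $O(m)$ vertices. This relation has size $O(\log m)$, and the resulting graph encodes the vertex cover problem with an additive gap of $\Delta^{-O(1)}$.

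A certificate with $\Delta=2^{O(S)}$ is easy to obtain, by telling the whole input of the circuit to every vertex outside $T$. Our main technical result does vastly better.

\begin{theo}\label{cert}
For every fixed $\delta>0$, every relation of size at most $S$ has an explicit $(\Delta,\delta)$-certificate of length $O(S)$ with $\Delta=2^{O(\log^* S)}$.
\end{theo}

The proof replaces $S$ by a power of $\log S$ while losing only a constant factor in $\Delta$. This takes two lemmas. The first halves the size with no loss at all in $\Delta$, but leaves behind a few short queries.

\begin{lemma}[The Halving Lemma]\label{half}
Let $\Lambda$ be a sufficiently large power of $2$, and let $S\ge\Lambda^2$. Every relation of size at most $S$ has an explicit $(1,O(1/\Lambda))$-reduction of length $O(S)$ to a relation $R'\cap Q$. Here $R'$ has size at most $S/2$, and $Q$ is the set of states in which certain queries, of total length $O(\Lambda\log S)$, are correct.
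\end{lemma}

The second lemma answers the queries of many halving steps at once.

\begin{lemma}\label{absorb}
Let $R$ have size at most $K$, and let $Q$ be the set of states in which some given queries, of total length at most $K$, are correct. Then $R\cap Q$ has an explicit $(16,0)$-reduction of length $K^{O(1)}$ to a relation of size $K^{O(1)}$.
\end{lemma}

Here is where the saving in Lemma \ref{half} comes from. Secret sharing turns a circuit into linear equations, which we pack into $d$ coordinates modulo a large constant $M$, with $d$ much smaller than $S$. Over the integers, such equations hold up to multiples of $M$, the carries. A sum-of-squares identity reduces the equations to a statement about the carries, which take only $O(d)$ bits however large $M$ is.

The identity involves inner products of two kinds. Those between the vectors of adjacent vertices are sharply concentrated, so checking them costs almost nothing. The difficulty lies in the inner product of the vector of a vertex with the carries. The carries are correlated with that vector, so by (R3) no neighbor may be told them. We split this inner product into eight sums, each of which looks like pure noise to the edge that evaluates it, and a remainder that depends on only $\Lambda$ coordinates. Reading these coordinates is the query.

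\section{Proof of Lemma \ref{half}}\label{halving}

Let $M$ be a product of $J$ distinct primes, all greater than $h$. The number $J$ will be chosen at the end of the section, as a function of $\Gamma$ alone. Until then, constants in $O(\cdot)$ do not depend on $M$, while those in $O_M(\cdot)$ may.

\subsection{From circuits to linear equations}\label{linear}

\begin{lemma}\label{lin}
Every relation of size at most $S$, where $S\ge J$, has an explicit $(1,0)$-reduction of length $O_M(S)$, with no checks, to a relation of the form
\begin{equation}\label{sums}
\sum_{i\in P_v}z^v_i=0\quad\text{in }\Z_M^d,\qquad\text{for every }v\in U\setminus B.
\end{equation}
Here $z^v_i$ is a function of the data of $i$, and $d$ is a power of $2$ with $S/J\le d=O(S/J)$.
\end{lemma}

\begin{proof}
Given a state in the relation, choose free inputs for which the circuit accepts, and share the value of every input and gate. It is enough to verify at most $S+1$ \emph{tests}: that each gate is evaluated correctly, that each non-free input equals the bit computed by its vertex, and that the output is $1$. Each test involves at most nine bits. For a suitable $v$, each of these bits is known to a vertex of $P_v$. Distribute the tests evenly among the prime factors of $M$.

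Consider a test on bits $\beta_1,\dots,\beta_r$, with set of satisfying assignments $Y\subseteq\{0,1\}^r$ and assigned prime $p$. It is satisfied if and only if the system
\begin{equation}\label{onehot}
\lambda_\zeta\lambda_{\zeta'}=0\ \ (\zeta\ne\zeta'),\qquad
\sum_{\zeta\in Y}\lambda_\zeta=1,\qquad
\sum_{\zeta\in Y}\zeta_i\lambda_\zeta=\beta_i\ \ (1\le i\le r)
\end{equation}
has a solution $(\lambda_\zeta)_{\zeta\in Y}$ over $\mathbb F_p$. For each $\zeta$, draw a uniform polynomial $g_\zeta$ of degree at most $2$ with $g_\zeta(0)=\lambda_\zeta$, and give $g_\zeta(j)$ to $b_j$ for $1\le j\le5$. Any two of these five values are independent and uniform. As $T$ receives nothing, (R3) holds with $\Delta=1$.

Fix $\alpha_1,\dots,\alpha_5\in\mathbb F_p$ such that $\sum_j\alpha_jg(j)=g(0)$ whenever $\deg g\le4$. We impose the following equations on the data. First, for each $\zeta$, we impose the two linear equations which say that the five stored values lie on a polynomial of degree at most $2$. Second, we impose (\ref{onehot}), with $\lambda_\zeta$ replaced by $\sum_j\alpha_jg_\zeta(j)$ and $\lambda_\zeta\lambda_{\zeta'}$ replaced by $\sum_j\alpha_jg_\zeta(j)g_{\zeta'}(j)$. The data drawn above satisfy these equations. Conversely, in any state that satisfies them the numbers $g_\zeta(0)$ solve (\ref{onehot}), so the test holds.

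Each equation says that a sum of terms, each computed by a single vertex of $P_v$, is zero. Each test gives $O(1)$ equations, so there are $O(S/J)$ equations for each $v$ and each prime. Pad these lists to a common length $d$ with trivial equations, and combine them by the Chinese remainder theorem.
\end{proof}

\subsection{Hiding an inner product}\label{hidden}

\begin{lemma}\label{star}
Let $D=2^L\Lambda$ with $L\ge1$, let $\xi>0$, and suppose that a vertex $v$ computes from its data a vector $y\in\{0,\dots,M-1\}^D$. One can introduce new data of length $O_M(D)$, eight checks, a query at $v$ of length $O_M(\Lambda\log D)$, and a circuit of size $O(D)+O_M(\Lambda\log D)$, as follows. The circuit reads the new data and some free inputs, which include a vector $\kappa\in\{\pm1\}^D$. It either rejects or outputs an integer $W$.
\begin{enumerate}
\item If the checks pass and the query is correct, then every output satisfies $|W-\ip\kappa y|\le8\xi D$.
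\item For every old state and every $\kappa$, the new data can be drawn so that (R3) holds with $\Delta=1$, the query is correct, the circuit does not reject for some setting of the other free inputs, and the checks pass with probability at least $1-8M^2/(\xi^2\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le k\le L$, let $\I_k$ be the partition of $\{1,\dots,D\}$ into consecutive intervals of length $2^k$. Thus $|\I_L|=\Lambda$. A \emph{marking} assigns to each of these intervals $I$ a position $p_I\in I$ and a sign $s_I\in\{\pm1\}$, where $s_{\{j\}}=\kappa_j$. Given a marking, an interval $I\in\I_k$ with $k\ge1$ and with halves $I_0,I_1$ has four \emph{tokens},
\begin{equation}\label{tokens}
(p_{I_0},s_{I_0}),\qquad(p_{I_1},s_{I_1}),\qquad(p_I,-s_I),\qquad(p_I,-s_I).
\end{equation}
A token is an element of $I\times\{\pm1\}$, written as a string of $k+1$ bits.

We now describe the new data. The intervals in $\I_k$ are \emph{served} by $e_1(v),\dots,e_4(v)$ if $k$ is odd, and by $e_5(v),\dots,e_8(v)$ if $k\ge2$ is even. An edge $e$ has one value $(p_{e,I},s_{e,I})\in I\times\{\pm1\}$ for each interval $I$ that it serves. Its check is that $|\sigma_e|\le\xi D$, where
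$$
\sigma_e=\sum_{I\text{ served by }e}\frac{|I|}{2}\,s_{e,I}\,y_{p_{e,I}} .
$$
In the query, $\pi'$ and $\pi''$ name one position in each $I\in\I_L$, and $f$ returns the entries of $y$ in these positions. We write $\gamma=(\gamma_I)_{I\in\I_L}$.

The free inputs of the circuit describe a marking. The circuit verifies that the four values for each interval are its four tokens in some order, and that $\pi'=(p_I)_{I\in\I_L}$. It then outputs $W=2^L\sum_{I\in\I_L}s_I\gamma_I$. An interval in $\I_k$ requires $O(k+1)$ inputs and gates, and $\sum_k(k+1)D/2^k=O(D)$. Computing $W$ requires $O_M(\Lambda\log D)$ more.

To prove item 1, put $W_k=2^k\sum_{I\in\I_k}s_Iy_{p_I}$. Then $W_0=\ip\kappa y$, and $W_L=W$ since the query is correct. By (\ref{tokens}), the intervals in $\I_k$ contribute exactly $W_{k-1}-W_k$ to $\sum_e\sigma_e$. Hence $\sum_e\sigma_e=\ip\kappa y-W$, and item 1 follows.

To prove item 2, choose the positions $p_I\in I$ independently and uniformly, and put $s_I=\kappa_{p_I}$. Hand out the four tokens of each interval in an independent, uniformly random order. Let $\pi'=\pi''=(p_I)_{I\in\I_L}$, and share the correct answer $\gamma$.

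Consider the value of an edge $e$ for an interval $I$. With probability $1/2$ it is one of the first two tokens, and then it is distributed as $(p,\kappa_p)$ with $p$ uniform in $I$. Otherwise it is distributed as $(p,-\kappa_p)$ with $p$ uniform in $I$. So it is uniform on $I\times\{\pm1\}$, whatever $\kappa$ is. This value depends only on $p_I,p_{I_0},p_{I_1}$ and the order chosen for $I$. Since $e$ serves levels of only one parity, different intervals served by $e$ use disjoint sets of these variables. Thus the whole list of values of $e$ is uniform. The strings $\pi'$ and $\pi''$ are uniform too, so (R3) holds with $\Delta=1$.

Finally, $\sigma_e$ is a sum of independent terms of mean zero, and its variance is at most
$$
\sum_{k=1}^L\frac D{2^k}\,4^{k-1}M^2\le2^LDM^2=\frac{M^2D^2}\Lambda .
$$
Chebyshev's inequality completes the proof.
\end{proof}

\subsection{A sum of squares supported on edges}\label{squares}

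Fix $v\notin B$, write $P=P_v$, and order $P$ arbitrarily. The paths of Lemma \ref{network} form three subdivisions of $K_6$ with branch set $P$ and with disjoint interiors. No edge of these subdivisions is contained in $T$.

Let $\Sigma$ be one of them, and introduce a variable $y_w$ for each vertex $w$ of $\Sigma$. Let $\Phi$ consist of the linear form $\sum_{i\in P}y_i$ and, for each path $i=w_0,w_1,\dots,w_r,j$ of $\Sigma$ with $i<j$ in $P$, the forms
$$
y_{w_t}-y_{w_{t-1}}+y_j\qquad(1\le t\le r).
$$
There are at most $h$ forms. A \emph{solution on $\Sigma$} is an assignment of vectors $y_w\in\Z_M^d$ on which all the forms vanish. Equivalently, $\sum_{i\in P}y_i=0$ and $y_{w_t}=y_i-ty_j$ along each path.

\begin{claim}\label{forms}
\begin{enumerate}
\item There are integers $q_w,q_{ww'}$ such that
$$\sum_{\varphi\in\Phi}\varphi(y)^2=\sum_{w\in V(\Sigma)}q_wy_w^2+\sum_{ww'\in E(\Sigma)}q_{ww'}y_wy_{w'}.$$
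\item In a uniformly random solution on $\Sigma$, the vectors of any two vertices are independent and uniform.
\end{enumerate}
\end{claim}

\begin{proof}
The mixed terms in the squares of the forms of one path add up to
$$-2\sum_{t=1}^ry_{w_t}y_{w_{t-1}}+2y_jy_{w_r}-2y_jy_i .$$
The last term cancels the term $2y_iy_j$ of $(\sum_{i\in P}y_i)^2$, and the others lie on edges. This proves item 1.

For item 2, the two vectors are distinct expressions of the form $y_i$ or $y_i-ty_j$ with $1\le t<h$. They involve at most four of the vectors $y_i$, $i\in P$, and any four of these are independent and uniform. The two expressions have either different supports or different values of $t$. Hence they are linearly independent modulo every prime greater than $h$.
\end{proof}

\subsection{Completing the reduction}

We use two small constants. First we choose $\eta>0$ in terms of $M$, and then $\xi>0$ in terms of $\Gamma$, $M$ and $\eta$. The number $\Lambda$ is large in terms of all of these.

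Apply Lemma \ref{lin}. It remains to reduce the relation (\ref{sums}). We perform the following three steps for each $v\notin B$, with independent randomness. We write $P=P_v$ and $z_i=z_i^v$.

\paragraph{Step 1: Splitting.}
Draw two independent uniform families $y^1,y^2\in(\Z_M^d)^P$, each with sum zero, and give $(y^1_i,y^2_i)$ to $i\in P$. In any state, $i$ can compute $y^3_i=z_i-y_i^1-y_i^2$. For $s=1,2,3$, extend $y^s$ to a solution on the $s$-th subdivision, and give each interior vertex its vector.

If (\ref{sums}) holds, then any two of $y^1,y^2,y^3$ are independent uniform solutions. By Claim \ref{forms}, the new data of two branch vertices, or of two interior vertices, are therefore uniform. The same holds for a branch vertex $i$ and an interior vertex of the $s$-th subdivision, because the new data of $i$ are in bijection with $(y_i^s,y_i^{s'})$ for any $s'\ne s$. The set $T$ contains no interior vertex and at most one branch vertex. So (R3) holds with $\Delta=1$.

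\paragraph{Step 2: Verifying each part approximately.}
We treat each of the three subdivisions $\Sigma$ separately and drop the index $s$. View each $y_w$ as an integer vector in $\{0,\dots,M-1\}^d$. For vectors $k_\varphi\in\{0,\dots,5\}^d$, $\varphi\in\Phi$, put
$$
\Psi=\sum_{\varphi\in\Phi}\|\varphi(y)-Mk_\varphi\|^2 .
$$
If $y$ is a solution on $\Sigma$, then $\Psi=0$ for a suitable choice of the $k_\varphi$, which we call the \emph{carries}. In any state, and for any choice of the $k_\varphi$, the vector $\sum_{i\in P}y_i$ is nonzero modulo $M$ in at most $\Psi$ coordinates.

Let $\varphi_w\in\{0,\pm1\}$ be the coefficient of $y_w$ in $\varphi$, and put $\lambda_w=\sum_\varphi\varphi_wk_\varphi$. By Claim \ref{forms},
\begin{equation}\label{expand}
\Psi=\sum_wq_w\|y_w\|^2+\sum_{ww'\in E(\Sigma)}q_{ww'}\ip{y_w}{y_{w'}}-2M\sum_w\ip{\lambda_w}{y_w}+M^2\sum_\varphi\|k_\varphi\|^2 .
\end{equation}

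Let $\rho$ be a power of $2$ between $5h$ and $10h$, and put $D=2\rho d$. The entries of $\lambda_w$ are at most $\rho$ in absolute value. So we can write $2\lambda_w$, by a fixed coordinatewise rule, as a sum of $2\rho$ vectors in $\{\pm1\}^d$. Let $\kappa_w\in\{\pm1\}^D$ be their concatenation, and let $\tilde y_w$ be the concatenation of $2\rho$ copies of $y_w$. Then $\ip{\kappa_w}{\tilde y_w}=2\ip{\lambda_w}{y_w}$.

Since $d\ge\Lambda^2/J$, we have $D=2^L\Lambda$ for some integer $L\ge1$. Apply Lemma \ref{star} to each vertex $w$ of $\Sigma$ and the vector $\tilde y_w$, and call the output $W_w$. We draw the new data independently for the different applications, with $\kappa_w$ computed from the carries. In addition, on each edge $ww'$ of $\Sigma$ we check that
\begin{equation}\label{typical}
\bigl|\ip{y_w}{y_{w'}}-d(M-1)^2/4\bigr|\le\xi D .
\end{equation}

Define
$$
\widetilde\Psi=\sum_wq_w\|y_w\|^2+\frac{d(M-1)^2}4\sum_{ww'\in E(\Sigma)}q_{ww'}-M\sum_wW_w+M^2\sum_\varphi\|k_\varphi\|^2 .
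$$
The new relation $R'$ has the $k_\varphi$ among its free inputs. It requires that none of the circuits of Lemma \ref{star} rejects, when $\kappa_w$ is computed from the $k_\varphi$, and that $\widetilde\Psi\le\eta d$. Compare $\widetilde\Psi$ with (\ref{expand}). If the checks pass, the queries are correct and no circuit rejects, then $|\Psi-\widetilde\Psi|=O_M(\xi d)$. We choose $\xi$ so small that in this case
\begin{equation}\label{close}
|\Psi-\widetilde\Psi|\le\eta d .
\end{equation}

\paragraph{Step 3: Making the verification exact.}
Put $d'=\lceil d/\log M\rceil$. Choose $\eta$ so small that fewer than $2^{d'}$ nonzero vectors of $\Z_M^d$ have at most $6\eta d$ nonzero entries. There is a linear map $\psi:\Z_M^d\to\Z_M^{d'}$ that vanishes on none of these vectors. Indeed, a nonzero vector is annihilated by at most half of all possible rows. So the rows can be chosen greedily, in time $2^{O_M(d)}$, each one halving the set of vectors annihilated so far. The relation $R'$ also requires that $\sum_{i\in P}\psi(z_i)=0$.

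\medskip

This completes the description of $R'$. Let $Q$ be the set of states in which all the queries of Step 2 are correct. There are $O(1)$ queries, of total length $O_M(\Lambda\log S)$, and the new data have length $O_M(S)$.

To prove (R1), suppose that a state in $R'\cap Q$ passes the checks. By (\ref{close}), $\Psi\le2\eta d$ for each of the three subdivisions. Hence $\sum_iz_i=\sum_s\sum_iy_i^s$ has at most $6\eta d$ nonzero entries. It is annihilated by $\psi$, so it is zero, and (\ref{sums}) holds.

To prove (R2), suppose that (\ref{sums}) holds and draw the data as described. By Claim \ref{forms} and Chebyshev's inequality, each check (\ref{typical}) fails with probability $O_M(1/d)$. With Lemma \ref{star}, it follows that all the checks pass with probability $1-O_M(1/\Lambda)$. The queries are always correct. For the carries we have $\Psi=0$, so when the checks pass, (\ref{close}) gives $\widetilde\Psi\le\eta d$. The requirement of Step 3 follows from (\ref{sums}).

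Property (R3) holds with $\Delta=1$, since it holds for each batch of new data conditionally on all the earlier data.

It remains to bound the size of $R'$. The circuit does not read the vectors $y_w$ or $z_i$, because each vertex computes $\|y_w\|^2$ and $\psi(z_i)$ from its own data. The $k_\varphi$, the $\kappa_w$ and the sum $\sum_\varphi\|k_\varphi\|^2$ take $O(d)$ inputs and gates. The circuits of Lemma \ref{star} take $O(d)+O_M(\Lambda\log S)$. Step 3 takes $O(d'\log M)=O(d+\log M)$, and the remaining arithmetic takes $O_M(\log^2S)$. So the size is at most
$$
O(S/J)+O_M(\Lambda\log^2S).
$$
The first implicit constant does not depend on $M$, so we can choose $J$ to make the first term at most $S/4$. Since $\Lambda\le\sqrt S$, the second term is at most $S/4$ once $\Lambda$ is large. Now $M$ depends only on $\Gamma$, and Lemma \ref{half} follows. \qed

\section{Proofs of Lemma \ref{absorb} and Theorem \ref{cert}}\label{recursion}

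\begin{proof}[Proof of Lemma \ref{absorb}]
Concatenate the queries at each vertex $v$ into one query $(\pi',\pi'',\gamma,f)$, and pad $\gamma$ and the output of $f$ with zeros to length $K$. Let $q$ be a prime with $4K<q\le8K$. For $\omega\in\{0,1\}^K$, let $\chi(\omega)\in\{0,1\}^{\mathbb F_q\times\mathbb F_q}$ be the indicator vector of the graph of the polynomial $\sum_i\omega_iX^{i-1}$. The integer $\ip{\chi(\omega)}{\chi(\omega')}$ equals $q$ if $\omega=\omega'$, and is less than $K$ otherwise.

For each $v$, the edges $e_9(v)$ and $e_{10}(v)$ get new values $u',u''\in\Z_{2q}^{\mathbb F_q\times\mathbb F_q}$, respectively. Their checks are
$$
\ip{u'}{\chi(f(x_v,\pi'))}\in[q,3q/2)\qquad\text{and}\qquad\ip{u''}{\chi(f(x_v,\pi''))}\in[0,q/2),
$$
where the inner products are reduced modulo $2q$. The new relation requires $R$ and, for every $v$, that $\pi'=\pi''$ and $u'-u''=\chi(\gamma)$. Its size is $K^{O(1)}$.

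Suppose that this relation holds and the checks pass, and put $\omega=f(x_v,\pi')=f(x_v,\pi'')$. Subtracting the two checked quantities shows that $\ip{\chi(\gamma)}{\chi(\omega)}$ lies in $(q/2,3q/2)$. Hence $\omega=\gamma$, and the query is correct. This proves (R1).

Given a state in $R\cap Q$, choose $u''$ uniformly among the vectors that pass its check, and put $u'=u''+\chi(\gamma)$. Do this independently for each $v$. Both checks pass, so (R2) holds with $\delta=0$. Since $\chi(\gamma)$ has an entry equal to $1$, at least a quarter of all vectors are eligible for $u''$. So each of $u',u''$ has density at most $4$. An edge receives at most one value on behalf of each of its two endpoints, so (R3) holds with $\Delta=16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cert}]
We first describe one \emph{round}, for a relation of size at most $S$ with $S$ large. Let $\Lambda$ be a power of $2$ between $\log^2S$ and $2\log^2S$. Apply Lemma \ref{half} with the size bounds $S,S/2,S/4,\dots$ until the bound drops below $\Lambda^2$, carrying along the queries of the earlier applications. There are at most $\log S$ applications. Their total length is $O(S)$, their total error is $O(1/\log S)$, and their queries have total length $O(\log^4S)$. Now apply Lemma \ref{absorb} with $K=O(\log^4S)$. Altogether we obtain a $(16,O(1/\log S))$-reduction of length $O(S)$ to a relation of size at most $(\log S)^b$, for a constant $b$.

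Perform rounds as long as the size bound exceeds a large constant $S_0$. Two consecutive rounds reduce the bound from $S$ to less than $\log S$, so there are $O(\log^*S)$ rounds. The logarithm of the bound is at least halved in each round. Hence the total length is $O(S)$, and the total error is $O(1/\log S_0)$, which is at most $\delta$ if $S_0$ is large.

We are left with a relation of size at most $S_0$. Give every vertex outside $T$ a copy of an accepted input string of its circuit. On each edge of $\Gamma-T$, check that the two copies are equal and are accepted. On $e_1(v)$, check that the copy at the other endpoint agrees with the input bits computed by $v$. Since $\Gamma-T$ is connected, this is a $(4^{S_0},0)$-certificate. Composing all the reductions proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{hardness}

We reduce from the following problem. The \emph{cover number} $\tau$ of a hypergraph is the least size of a set of vertices that meets every edge.

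\begin{claim}\label{cover}
There is $\delta>0$ such that the following is $NP$-hard: given a $3$-partite $3$-uniform hypergraph with three classes of size $m=2^\ell$ and at most $m$ edges, approximate $\tau$ within $4\delta m$.
\end{claim}

\begin{proof}
By \cite{PY,ALMSS}, for some degree bound and some $\delta'>0$, it is $NP$-hard to approximate the cover number of a bounded-degree graph on $m'$ vertices within $\delta'm'$. Subdivide every edge twice. This increases the cover number by exactly the number of edges, and the new graph has an obvious proper $3$-coloring. Add to each edge a new vertex in the class that it misses. The cover number does not change, since a new vertex in a cover can be replaced by another vertex of its edge. Finally, pad the classes with isolated vertices to a suitable size $m=O(m')$.
\end{proof}

Write $F\to F'$ if there is a homomorphism from $F$ to $F'$. Since $\F$ is finite, there is $F\in\F$ such that every $F'\in\F$ with $F'\to F$ also satisfies $F\to F'$. Let $H$ be a smallest subgraph of $F$ with $F\to H$. Then $H$ has the same chromatic number as $F$, and every homomorphism from $H$ to itself is an automorphism. Let $\Gamma\subseteq H$ be given by Lemma \ref{network}.

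Take a hypergraph as in Claim \ref{cover}, with at least one edge, and identify each of its classes with $\{0,1\}^\ell$. Let the data of $b_1$ be an edge of the hypergraph. Let the data of $t_0$ be a triple $(x_{t_0}^1,x_{t_0}^2,x_{t_0}^3)$ of $\ell$-bit strings, and let the data of each of $t_1,t_2,t_3$ be one $\ell$-bit string. For all other vertices, $X_v$ is a single point. The \emph{$j$-th label} of a state is $x_{t_0}^j\oplus x_{t_j}$, viewed as a vertex in the $j$-th class.

Let $R$ be the relation that the three labels form the edge $x_{b_1}$. As $b_1$ can compute the three vertices of its edge, $R$ has size $O(\ell)$. Theorem \ref{cert} gives a $(\Delta,\delta)$-certificate for $R$ with $\Delta=2^{O(\log^*m)}$ and $|A_v|\le m^{O(1)}$. For $v\in V(H)\setminus U$, let $X_v$ and $A_v$ be single points.

Put $\theta=\lceil\Delta/\delta\rceil$ and $N=N_0\prod_v|X_v||A_v|$, where $N_0$ is a large constant. The graph $G$ has a class $V_v=X_v\times A_v\times\{1,\dots,n_v\}$ for each $v\in V(H)$. The integers $n_v\ge N_0$ are chosen so that
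$$
|V_{t_0}|=N,\qquad|V_{t_1}|=|V_{t_2}|=|V_{t_3}|=\theta N,\qquad|V_v|=\theta^2N\quad(v\notin T).
$$
A vertex of $V_v$ and a vertex of $V_w$ are adjacent if $vw\in E(H)$ and their data pass all the checks on $vw$. The number $n$ of vertices satisfies $m\le n\le m^{O(1)}$, and $G$ can be constructed in time $m^{O(1)}$.

Call the edges between $V_{t_0}$ and $V_{t_j}$, for $j=1,2,3$, \emph{special}. There are no checks inside $T$, so these three bipartite graphs are complete. Every special edge has a label. For a fixed vertex of $V_{t_0}$, each vertex of the hypergraph is the label of exactly $\theta N/m$ of its special edges. A \emph{transversal} is a choice of one vertex from each class. It is a \emph{copy} in a subgraph $G'$ of $G$ if its vertices in $V_v$ and $V_w$ are adjacent in $G'$ for every $vw\in E(H)$.

\begin{claim}\label{upper}
$E'_\F(G)\le\tau\cdot\theta N^2/m$.
\end{claim}

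\begin{proof}
Delete the special edges whose labels lie in a minimum cover, and call the result $G'$. By (R1), the three labels of a copy in $G$ form an edge of the hypergraph. So no transversal is a copy in $G'$.

Suppose that $G'$ contains some $F'\in\F$. Then $F'\to G'\to H\to F$, so $F\to F'$ by the choice of $F$, and therefore $H\to G'$. The composition of this homomorphism with the projection $G'\to H$ is an automorphism of $H$. Hence its image is a transversal that is a copy in $G'$, a contradiction.
\end{proof}

\begin{claim}\label{lower}
$E'_\F(G)\ge(\tau-3\delta m)\cdot\theta N^2/m$.
\end{claim}

\begin{proof}
Let $Z$ be a smallest set of edges such that $G-Z$ is $\F$-free. By Claim \ref{upper}, $|Z|\le\theta N^2$. Choose a random transversal as follows. Pick the edge $x_{b_1}$ and the triple $x_{t_0}$ independently and uniformly, and complete them to the unique $x\in R$. Draw $a\sim\mu_x$, and pick the last coordinates of all the vertices independently and uniformly. We bound the probabilities of three events.

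\begin{enumerate}
\item \emph{The transversal is not a copy in $G$.} By (R2), this has probability at most $\delta$.

\item \emph{The transversal spans a non-special edge of $Z$.} If $vw\in E(H)$ is not one of the edges $t_0t_j$, then $(x_v,x_w)$ is uniform on $X_v\times X_w$, and $|V_v||V_w|\ge\theta^2N^2$. By (R3), any given non-special edge is spanned with probability at most $\Delta/(\theta^2N^2)$. So the event has probability at most $\Delta/\theta\le\delta$.

\item \emph{The transversal is a copy in $G-Z$.} Given $(x,a)$, the transversal is uniform in a product of sets of size at least $N_0$. Erd\H{o}s \cite{Erdos} proved that, for fixed $r,t,\delta$ and large $N_0$, every $r$-partite $r$-uniform hypergraph with classes of size at least $N_0$ and density at least $\delta$ contains a complete $r$-partite hypergraph with classes of size $t$. Apply this with $r=|V(H)|$ and $t=|V(F)|$. If the conditional probability of the event were at least $\delta$, then $G-Z$ would contain the $t$-blowup of $H$, and hence $F$. So the event has probability at most $\delta$.
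\end{enumerate}
If none of the three special edges of the transversal lies in $Z$, then one of these events occurs. So this has probability at most $3\delta$.

For $\alpha\in V_{t_0}$ and a vertex $s$ of the hypergraph, let $g_\alpha(s)$ be the fraction of the special edges at $\alpha$ with label $s$ that lie in $Z$. By (R3), the vertex $\alpha$ of the transversal in $V_{t_0}$ is uniform and independent of the edge $e=x_{b_1}$. Given $\alpha$ and $e$, again by (R3), its vertices in $V_{t_1},V_{t_2},V_{t_3}$ are independent, and each is uniform among those that produce the required label. Therefore
$$
\E_\alpha\E_e\prod_{s\in e}\bigl(1-g_\alpha(s)\bigr)\le3\delta .
$$

Now pick a random $\alpha$, select each vertex $s$ independently with probability $g_\alpha(s)$, and add one vertex from each edge that is not yet covered. The result is a cover. As there are at most $m$ edges, taking expectations gives
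$$
\tau\le\E_\alpha\sum_sg_\alpha(s)+3\delta m\le\frac{m|Z|}{\theta N^2}+3\delta m .\qedhere
$$
\end{proof}

By the last two claims, $mE'_\F(G)/(\theta N^2)$ is within $3\delta m$ of $\tau$. Since $n\le|V(H)|\theta^2N$, an error of $\epsilon n^2$ in $E'_\F(G)$ changes this quantity by at most $\epsilon|V(H)|^2\theta^3m$. We have $\theta=2^{O(\log^*n)}$. So for $\epsilon=2^{-C\log^*n}$ with $C$ large enough, this change is at most $\delta m$. An approximation of $E_\F(G)$ within $\epsilon$ thus gives $\tau$ within $4\delta m$, which is $NP$-hard by Claim \ref{cover}. This proves Theorem \ref{main}. \qed

\section{Proofs of the Results on Running Time}\label{algorithms}

\begin{proof}[Proof of Proposition \ref{alg}]
We use three known results.
\begin{enumerate}
\item Fox \cite{Fox}: if $E_{\{F\}}(G)>\epsilon$, then $G$ has at least $\delta n^{|V(F)|}$ copies of $F$, where $1/\delta\le\tower(O_F(\log(1/\epsilon)))$.
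\item Gishboliner, Kushnir and Shapira \cite{GKS}: suppose that every graph on at least $n_0$ vertices that is $\epsilon/2$-far from a hereditary property has induced density at least $\delta$ of some graph on at most $r$ vertices that violates the property. Then for $q=2^{\mathrm{poly}(r/\delta,\log n_0)}$, the normalized distances of $G$ and of a random induced $q$-vertex subgraph from the property differ by at most $\epsilon$ with probability at least $2/3$.
\item Fox, Lov\'asz and Zhao \cite{FLZ}: an $\eta$-regular Frieze--Kannan partition with at most $2^{\eta^{-O(1)}}$ parts can be found deterministically in time $\eta^{-O(1)}n^2$.
\end{enumerate}
If $E_\F(G)\ge\epsilon/2$, then $E_{\{F\}}(G)\ge\epsilon/(2|\F|)$ for some $F\in\F$. A constant fraction of the copies of $F$ induce the same graph. So by item 1, item 2 applies to $\F$-freeness with $q\le\tower(O(\log(1/\epsilon)))$.

If $n<100q^2$, use exhaustive search. Otherwise apply item 3 with $\eta=2^{-O(q^2)}$ small enough. By the counting lemma for such partitions, the densities between the parts determine the distribution of a random induced $q$-vertex subgraph up to total variation distance $1/10$. Output a median of $E_\F$ under the approximate distribution. More than half of this distribution lies within $\epsilon$ of $E_\F(G)$, so the median does too. The running time is $n^2$ times a function of $q$ that is bounded by a tower of constant height.
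\end{proof}

\begin{proof}[Proof of Corollary \ref{time}]
Let $C$ be as in Theorem \ref{main}, put $c=1/(2C)$, and run the algorithm with $\epsilon=2^{-C\log^*n}$. For large $n$ we have $\tower(c\log(1/\epsilon))=\tower(\frac12\log^*n)\le\log n$. So the two running times are $n^{O(1)}$ and at most $n^{\log n}$, respectively.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{open}

\begin{itemize}
\item Theorem \ref{main} says nothing about graphs of small chromatic number. The most interesting remaining case is the triangle. By the proof of Proposition \ref{alg}, hardness at error $2^{-O(\log^*n)}$ for triangles would, assuming $P\ne NP$, require tower-type bounds in the triangle removal lemma. Is the threshold of approximability governed by the removal lemma for every non-bipartite graph?

\item As any hard instances must, our graphs show that the removal lemma is inefficient for the graph $H$ of Section \ref{hardness}. When $\tau\ge4\delta m$ they are $2^{-O(\log^*n)}$-far from being $H$-free, while by (R1) at most an $m^{-3}=n^{-\Omega(1)}$ fraction of their transversals are copies.

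\item The reduction increases the size of the instance only polynomially. Hence, under the Exponential Time Hypothesis, achieving the error in Theorem \ref{main} requires time $2^{n^{\Omega(1)}}$. Changing the constant in front of $\log^*n$ thus takes the problem from polynomial to exponential complexity. It would be interesting to determine the critical constant for some graph, if it exists.

\item One may ask for the corresponding thresholds for finitely many forbidden induced subgraphs, and for uniform hypergraphs. In both settings the known algorithms are slower than the one in Proposition \ref{alg}.
\end{itemize}

\end{document}
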